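\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{stmt}{}[subsection]
\def\bp{\begin{stmt}}
\def\ep{\end{stmt}}
\def\btl{$\blacktriangleleft$}
\def\btr{$\blacktriangleright$}
\def\mn{\medskip\noindent}
\def\n{\noindent}
\def\e{\varepsilon}
\def\p{\partial}
\def\R{\mathcal R}
\def\bbR{\mathbb R}
\def\Gr{\mathrm{Gr}}
\def\rG{\mathrm G}
\def\Int{\mathrm{Int}\,}
\def\su{\mathrm{supp}\,}

\title{FLEXIBILITY AT ONE JET}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A jet $u$ in an open differential relation $\R$ is {\it flexible} if formal
solutions with values near $u$ can be deformed, inside $\R$, to genuine
ones. We show that $\R$ satisfies the relative parametric $h$-principle,
closed manifolds included, if and only if every component of every fibre of
$\R$ contains {\it one} flexible jet. The same is true for directed
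embeddings. For instance, a connected open set of $n$-planes which directs a
single round sphere satisfies the $h$-principle for {\it smooth} embeddings
of all closed $n$-manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Flexible jets}

Let $\R$ be an open differential relation of one of two kinds. Either $\R$
lies in a jet space $X^{(r)}$ and restricts sections of a bundle $X\to V$,
or it lies in a Grassmannian bundle $\Gr_nW$ and restricts the tangent
planes of embeddings $V^n\to W$. The {\it fibres} of $\R$ are taken over
$X^{(r-1)}$ in the first case and over $W$ in the second.

By the {\it complete $h$-principle} we mean the $h$-principle which is at
the same time parametric, relative and $C^{r-1}$-dense ($C^0$-dense for
embeddings). It applies to closed manifolds as well as to open ones.

We call a jet $u\in\R$ {\it flexible} if this $h$-principle holds for those
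formal solutions whose values are close to $u$. The genuine solutions which
replace them may use the whole of $\R$. So flexibility of $u$ is a statement
about problems with almost constant formal data. Precise definitions are in
Sections \ref{sec:def} and \ref{sec:main}.

\subsection{Main result and the idea of the proof}

Our main result (Theorem \ref{thm:main}) says that {\it $\R$ satisfies the
complete $h$-principle if and only if each connected component of each fibre
of $\R$ contains a flexible jet}. Nothing except openness is required of the
rest of the relation: neither ampleness nor invariance. In particular,
among relations with connected fibres the $h$-principle passes to larger
relations (\ref{thm:monotone}).

The reason is that the non-holonomic part of a formal solution of {\it any}
open relation can be confined to a prescribed small open set of jets
(\ref{thm:confine}). First we cut the non-holonomic part into small holes.
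Then we extend the genuine solution a little into each hole, so that across
a collar its jet runs along a prescribed path in the fibre of $\R$. A collar
with a fixed inner boundary does not allow this. But the inner boundary is
free, and we wiggle it once more for each small piece of the path. At the end
the hole has a very complicated shape, while the jet along its boundary is
almost constant and is as close as we please to the flexible one.

\subsection{Applications}

For relations $D^rf\in A$, with $A$ open and connected, we obtain a necessary
and sufficient condition for the complete $h$-principle in terms of periodic
solutions (\ref{thm:periodic}).

For smooth $A$-directed embeddings of closed manifolds, the complete
$h$-principle holds as soon as each component of each fibre of $A$ contains
the Gauss image of one round sphere (\ref{thm:sphere}). For an arbitrary open
$A$ wrinkles are needed, but their tangent planes can be prescribed
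(\ref{thm:wrinkles}).

For invariant first order relations on maps, ampleness can be replaced by a
condition on a single $n$-dimensional cube in each component of a fibre
(\ref{thm:cube}). As an example, we determine the weak homotopy type of the
space of closed immersed hypersurfaces whose Gauss map misses a given finite
set without antipodal pairs (\ref{thm:gauss}).

\subsection{History of the problem}

{\bf A. Criteria for the $h$-principle.}
On closed manifolds the basic criterion is Gromov's ampleness
\cite{Gr73,Gr86}. It was extended to iterated convex hull extensions in
\cite{Gr86,Sp98}, and to ampleness up to avoidance by
Mart\'{\i}nez-Aguinaga and del Pino \cite{MP21}. Another classical criterion
is the existence of a microextension \cite{dP76,Gr86}. A criterion of a
homotopical nature is due to Kupers \cite{Ku19}. The hypotheses of these
theorems concern the whole relation. To our knowledge, the reduction to a
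single jet is new.

\mn
{\bf B. Directed embeddings.}
For open manifolds and any open $A$ the $h$-principle is due to Gromov
\cite{Gr86}; see also \cite{RS01,EM02}. For closed manifolds he proved it
under an ampleness assumption, see \cite[Chapter 19]{EM02}, and it is false
for a general $A$. Spring \cite{Sp05} and Eliashberg and Mishachev
\cite{EM09} recovered it for every open $A$ by admitting cuspidal corners.
The present work started from the question of when the wrinkles of
\cite{EM09} can be dispensed with.

\mn
{\bf C. Spherical images.}
Gromov \cite[p.~186]{Gr86} gave a sufficient condition for a subset of $S^n$
to contain the spherical image of a closed immersed hypersurface. Answering
a question of Gromov, Ghomi \cite{Gh11} constructed explicit hypersurfaces
whose spherical images miss a finite set without antipodal pairs. These are
existence theorems.

\mn
{\bf D. Sources of the method.}
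Wiggling a hypersurface is the idea behind holonomic approximation
\cite{EM02}. \'Alvarez-Gavela \cite{AG18} combined it with Gromov's
decomposition into pure derivatives in order to control the cut-off region.
Massot and Theilli\`ere \cite{MT21} derived first order holonomic
approximation from convex integration. Our main lemma belongs to this circle
of ideas. Its extra feature is that the whole top order jet follows a given
path throughout the collar. Reduction to holes with standard boundary data
is familiar from overtwisted contact structures \cite{BEM15}.

\subsection{Remark}

Section \ref{sec:loc} is self-contained. Two known theorems, stated in the
Appendix, are used in Section \ref{sec:emb} only.

The results have the following limits. For $r\geq 2$ we treat only formal
solutions whose $(r-1)$-jet part is holonomic; for $r=1$ this is no
restriction. The main theorem gives no information when all jets of $\R$ are
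equivalent, as for symplectic forms. Finally, the conditions in
\ref{thm:sphere} and \ref{thm:cube} are only sufficient, and we do not
describe all sets $A$ which direct a closed submanifold.

\section{Localization of formal solutions}\label{sec:loc}

\subsection{Rotations and formal solutions}\label{sec:def}

{\bf A. Families.}
Manifolds have no boundary and carry auxiliary Riemannian metrics. Let
$\dim V=n$, let $P$ be a manifold of parameters, and let
$Z\subset P\times V$ be open. Jets and tangent planes are always taken along
$V$. We treat two cases simultaneously. In each of them there is a bundle
$\pi:J\to B$, and a {\it family} $f$ defines maps $Df:Z\to J$ and
$\bar f=\pi\circ Df:Z\to B$.
\begin{itemize}
\item[(S)] {\it Sections.} Here $X\to V$ is a smooth bundle, $r\geq1$,
$J=X^{(r)}$ and $B=X^{(r-1)}$. A family is a smooth map $f:Z\to X$ over $V$,
and $Df=j^rf$.
\item[(E)] {\it Embeddings.} Here $B=W^m$, $m>n$, and $J=\Gr_nW$. A family
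is a map $f:Z\to W$ such that $(p,v)\mapsto(p,f(p,v))$ is a smooth embedding
into $P\times W$, and $Df=\rG df$ is the Gauss map. If $V$ is oriented, the
planes may be taken oriented.
\end{itemize}

\n
{\bf B. Formal solutions.}
A {\it rotation} of $f$ is a homotopy $G_t:Z\to J$, $t\in[0,1]$, with
$G_0=Df$ and $\pi\circ G_t=\bar f$. Its {\it support} $\su G$ is the closure
of the set of points $z$ where the path $t\mapsto G_t(z)$ is not constant.
The support is always assumed compact.

Let $\R\subset J$ be open. The pair $(f,G)$ is a {\it formal solution} of
$\R$ if $G_1(Z)\subset\R$. It is {\it genuine} if, moreover,
$\su G=\varnothing$. In case (S) the fibres of $\pi$ are affine spaces, so up
to a contractible choice a formal solution is just a lift $G_1$ of
$j^{r-1}f$ to $\R$.

A {\it deformation} of $(f,G)$ is a homotopy of pairs $(f_s,G^s)$ which is
constant outside a compact subset of $Z$. When we assert the existence of a
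{\it small} deformation, we mean that $\bar f_s$ can be kept arbitrarily
close to $\bar f$. The relation $\R$ satisfies the {\it complete
$h$-principle} if, for all $P$ and $Z$, every formal solution admits a small
deformation through formal solutions to a genuine one. For closed $V$, taking
$P=\bbR^k$ shows that the space of solutions is then weakly equivalent to
the space of formal solutions.

A sufficiently small deformation over an open set $Z'\subset Z$ extends to
$Z$ by the constant one. In case (E) the extension consists of embeddings,
because the image of a compact subset of $Z'$ lies at a positive distance
from the image of $Z\setminus Z'$ in $P\times W$. So we may always replace
$Z$ by a neighborhood of the support, and treat disjoint compact pieces of
the support separately.

\mn
{\bf C. Charts.}
In a chart, $X=\bbR^n\times\bbR^q$ in case (S) and $W=\bbR^m$ in case (E).
Then $J=B\times\Phi$, where
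$$
\Phi=\mathrm{Sym}^r(\bbR^n)^*\otimes\bbR^q\quad\hbox{or}\quad
\Phi=\Gr_n(\bbR^m),
$$
and we regard $Df$ and $G_t$ as maps to $\Phi$. We use two operations on
rotations.
\begin{itemize}
\item {\it Extension.} Suppose that homotopies of $f$ and of $G_1$ are
given. Suppose also that a homotopy of the connecting paths is given outside
the interior of a compact smooth domain $Q\subset Z$. Then it extends over
$Q$, because the map which sends a path in $\Phi$ to its two ends is a
fibration.
\item {\it Contraction.} Given $\chi:Z\to[0,1]$, we can deform $G_t(z)$ to
$G_{\chi(z)t}(z)$. The end of each path moves along this path, and the new
support lies in $\su G\cap\su\chi$.
\end{itemize}

\subsection{Main theorem}\label{sec:main}

A point $u\in\R$ is a {\it flexible jet} of $\R$ if it has an open
neighborhood $U\subset\R$ with the following property: every formal solution
of $U$ admits a small deformation, through formal solutions of $\R$, to a
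genuine solution of $\R$.

\bp\label{thm:main}
{\bf (Flexibility at one jet)}
An open relation $\R\subset J$ satisfies the complete $h$-principle if and
only if each connected component of each fibre $\R_b=\R\cap\pi^{-1}(b)$,
$b\in B$, contains a flexible jet.
\ep

\n
If an open subrelation $\R_0\subset\R$ satisfies the complete $h$-principle,
then all its points are flexible jets of $\R$. Hence we get

\bp\label{thm:monotone}
{\bf (Monotonicity of the $h$-principle)}
Let $\R_0\subset\R$ be open relations such that $\R_0$ meets each component
of each fibre of $\R$. If $\R_0$ satisfies the complete $h$-principle, then
so does $\R$.
\ep

\n
We will deduce Theorem \ref{thm:main} from a statement which assumes no
flexibility at all.

\bp\label{thm:confine}
{\bf (Confinement of the non-holonomic part)}
Let $U\subset\R\subset J$ be open sets such that $U$ meets each component of
each fibre of $\R$. Then every formal solution of $\R$ admits a small
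deformation, through formal solutions, to a formal solution $(f,G)$ with
$G_1(\su G)\subset U$.
\ep

\n
\btl\,
{\bf Remark.} The proofs never change $P$. Thus \ref{thm:main} and
\ref{thm:monotone} hold for each fixed $P$, and in particular for the
non-parametric relative $h$-principle.
\btr

\subsection{Elementary homotopies}

In this section and the next one we work in a chart. Take a smooth compactly
supported function $a:Z\to\bbR$, a linear function $\ell$ and a vector $e$.
For $z\in Z$ and $\tau\in\bbR$ define a transformation $T^\tau(z)$ of $\Phi$
as follows.
\begin{itemize}
\item[(S)] Here $\ell\in(\bbR^n)^*$ and $e\in\bbR^q$, and $T^\tau(z)$ is the
translation by $\tau a(z)\,\ell^r\otimes e$.
\item[(E)] Here $\ell\in(\bbR^m)^*$, $e\in\bbR^m$ and $\ell(e)=0$, and
$T^\tau(z)$ is induced by the linear map
$\mathrm{Id}+\tau a(z)\,\ell\otimes e$.
\end{itemize}
A homotopy of maps $Z\to\Phi$ of the form $\tau\mapsto T^\tau H$,
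$\tau\in[0,1]$, is called {\it elementary}, with {\it amplitude} $a$.

\bp\label{lm:elementary}
{\bf (Decomposition of a homotopy)}
Any homotopy $H_t:Z\to\Phi$ can be approximated, uniformly on a given
compact set, by a finite concatenation of elementary homotopies which starts
at $H_0$. The amplitudes can be chosen to vanish near every point $z$ where
$H_t(z)$ does not depend on $t$.
\ep

\n
{\bf Proof.}
The tensors $\ell^r\otimes e$ span $\Phi$ in case (S), and the tensors
$\ell\otimes e$ with $\ell(e)=0$ span $\mathfrak{sl}_m$ in case (E). Fix an
ordered basis of such tensors. Any $\xi'\in\Phi$ close to $\xi$ is obtained
from $\xi$ by applying the corresponding transformations in order, with
coefficients which are continuous in $(\xi,\xi')$ and vanish for $\xi=\xi'$.
In case (S) this is clear. In case (E), apply the inverse function theorem in
$\mathrm{SL}_m$ to the shortest rotation which takes $\xi$ to $\xi'$.

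Now subdivide $[0,1]$ into short intervals $[t_i,t_{i+1}]$ and use this for
the pairs $H_{t_i}(z)$, $H_{t_{i+1}}(z)$. The coefficients are small, so all
intermediate positions are close to $H_{t_i}(z)$. It remains to approximate
each continuous coefficient by a smooth function supported in the set where
this coefficient is non-zero.
\qed

\subsection{Main lemma}

\bp\label{lm:main}
{\bf (Realization of a homotopy across a collar)}
Let $f$ be a family, $Y\subset Z$ a compact set, and $O$ a relatively
compact open neighborhood of $Y$. Let $H_t:Z\to\Phi$ be a homotopy such that
$H_0=Df$ on $Z\setminus Y$. Then for every $\e>0$ there exist a compact set
$C$ with $Y\subset C\subset O$, a homotopy of families $f_s$ with $f_0=f$,
and a homotopy of continuous functions $\theta_s:Z\to[0,1]$ with
$\theta_0=0$, such that:
\begin{itemize}
\item[{\rm (a)}] $f_s=f$ and $\theta_s=0$ outside a compact subset of $O$;
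\item[{\rm (b)}] $\bar f_s$ is $\e$-close to $\bar f$, and $f_s=f$ near
every point where $H_t$ does not depend on $t$;
\item[{\rm (c)}] $\theta_1=1$ near $C$;
\item[{\rm (d)}] $Df_s(z)$ is $\e$-close to $H_{\theta_s(z)}(z)$ for all $s$
and all $z\notin C$.
\end{itemize}
\ep

\n
{\bf Proof.}
By \ref{lm:elementary}, applied on $\overline O$, we may assume that $H$ is
a concatenation of $\kappa$ elementary homotopies. Rescale $t$, $s$ and
$\theta$ to the interval $[0,\kappa]$, so that
$$
H_{k+\tau}=T_k^\tau H_k,\qquad k=0,\dots,\kappa-1,\quad \tau\in[0,1].
$$
By induction on $k$ we construct $f_s$ and $\theta_s$ for $s\in[0,k]$, with
$0\leq\theta_s\leq s$, together with a compact set $C_k$ and an open set
$O_k$ such that
$$
Y\subset C_k\subset O_k\subset O,\qquad \theta_k=k\ \hbox{ on }O_k .
$$
They will satisfy (a) and (b), and also (d) outside $C_k$, with errors as
small as we wish. For $k=0$ take $C_0=Y$ and $O_0=O$.

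\mn
{\sl The wiggled hypersurface.}
Let $(a,\ell,e)$ be the data of $T_k$. Choose a smooth function
$y:Z\to[-3,3]$ which equals $3$ near $C_k$ and equals $-3$ outside a compact
subset of $O_k$. For a small $\delta>0$ choose a smooth function
$\beta:\bbR\to[0,1]$ which equals $1$ on $[-\delta,\delta]$ and is supported
in $(-2\delta,2\delta)$. Put
$$
\psi(\sigma,y)=\beta(y-\sin\sigma),\qquad
\bar\psi(y)=\frac1{2\pi}\int_0^{2\pi}\psi(\sigma,y)\,d\sigma .
$$
Note that $\bar\psi\to0$ uniformly as $\delta\to0$. Let $\Psi(\sigma,y)$ be
the function which is periodic in $\sigma$, has zero mean, and satisfies
$$
\p_\sigma^{\,r}\Psi=\psi-\bar\psi ;
$$
in case (E) we take $r=1$. It vanishes for $|y|\geq2$.

We regard $\ell$ as a function on $Z$, through the coordinates on $V$ in case
(S) and through $f_k$ in case (E). For a large $N$ put
$$
h=y-\sin N\ell:Z\to\bbR .
$$

\n
{\sl The perturbation.}
Let $s\in[0,1]$. In case (S) set
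$$
f_{k+s}=f_k+sN^{-r}a\,\Psi(N\ell,y)\,e .
$$
The derivatives of order less than $r$ change by $O(1/N)$. The derivative of
order $r$ changes by
$sa\,(\beta(h)-\bar\psi(y))\,\ell^r\otimes e+O(1/N)$.

In case (E), transfer $a$ and $y+3$ to the image of $Z$ in $P\times\bbR^m$
under the embedding given by $f_k$, and extend them to smooth compactly
supported functions on $P\times\bbR^m$. For each $p\in P$ define
$$
\varphi_s(w)=w+sN^{-1}a(p,w)\,\Psi\big(N\ell(w),y(p,w)\big)\,e .
$$
Since $\ell(e)=0$, this map preserves every line parallel to $e$ and has
derivative $1+O(1/N)$ along it. So for large $N$ it is a compactly supported
diffeomorphism of $\bbR^m$. Its differential is
$$
d\varphi_s=\mathrm{Id}+sa\,\big(\psi(N\ell,y)-\bar\psi(y)\big)\,\ell\otimes e
+O(1/N).
$$
Set $f_{k+s}=\varphi_s\circ f_k$. This is again a family of embeddings.

In both cases, choosing first $\delta$ and then $N$, we obtain
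$$
\bar f_{k+s}\approx\bar f_k,\qquad
Df_{k+s}\approx T_k^{\,s\beta(h)}Df_k \eqno(1)
$$
uniformly on $Z$, with arbitrarily small errors. The perturbation is
supported in $\su a\cap\{|y|\leq2\}$.

\mn
{\sl The new time function.}
Let $\vartheta=\beta(h)$ where $h\leq0$, and $\vartheta=1$ where $h\geq0$.
This function is continuous, and its support is a compact subset of $O_k$.
Put
$$
\theta_{k+s}=\theta_k+s\vartheta,\qquad
C_{k+1}=\{h\geq0\},\qquad O_{k+1}=\{h>-\delta\}.
$$
Then $C_k\subset C_{k+1}\subset O_{k+1}\subset O_k$, the set $C_{k+1}$ is
compact, and $\theta_{k+1}=k+1$ on $O_{k+1}$. Conditions (a) and (b) are
preserved.

Outside $C_{k+1}$ we have $\beta(h)=\vartheta$ and
$Df_k\approx H_{\theta_k}$. Therefore (1) gives
$$
Df_{k+s}\approx T_k^{\,s\vartheta}H_{\theta_k}=H_{\theta_{k+s}}
\qquad\hbox{on } Z\setminus C_{k+1}.
$$
The equality is trivial where $\vartheta=0$, and elsewhere it holds because
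$\theta_k=k$. The error inherited from the previous step is multiplied at
most by the Lipschitz constant of the transformations $T_k^\tau(z)$,
$\tau\in[0,1]$, and this constant was fixed before the induction began. This
completes the step. Finally, take $C=C_\kappa$.
\qed

\mn
\btl\,
{\bf Remark.} No transversality between $\ell$ and $y$ was used, and the set
$\{h=0\}$ may be singular. This is why the parametric case needs no separate
argument.
\btr

\subsection{Fragmentation}

\bp\label{lm:fragment}
{\bf (Cutting the support into small pieces)}
Let $G$ be a rotation of $f$, and let an open cover of $Z$ be given. There
is a deformation of $(f,G)$, during which $\bar f$ and $G_1$ move arbitrarily
little, after which the support is a finite disjoint union of compact sets,
each contained in a member of the cover.
\ep

\n
{\bf Proof.}
Cover $K=\su G$ by open sets $Z_1,\dots,Z_l$ such that each of them lies in
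a member of the cover and is mapped by $\bar f$ into a chart. We argue by
induction on $l$.

Put $Y=K\setminus(Z_2\cup\dots\cup Z_l)$, and apply \ref{lm:main} on $Z_1$
with $H=G$. Choose compact smooth domains $Q'$ and $Q$ in $Z_1$ such that
$$
C\subset\Int Q',\qquad Q'\subset\Int Q,\qquad \theta_1=1\ \hbox{ near }Q .
\eqno(2)
$$
We keep the end point $G_1(z)\in\Phi$ fixed. For $z\notin C$ we join
$Df_s(z)$ to it in two stages: first along the short geodesic to
$G_{\theta_s(z)}(z)$, and then along $G_t(z)$, $t\geq\theta_s(z)$. If
$\lambda<\e$ is the length of the geodesic, we parametrize the two stages
linearly by $[0,\lambda]$ and $[\lambda,1]$.

These paths depend continuously on $(z,s)$. They coincide with the original
paths for $s=0$, and also outside a compact subset of $Z_1$. By (b) they are
constant for $z\notin K$. We use them outside $\Int Q'$ and extend the
homotopy over $Q'$.

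For $s=1$ the paths near $\p Q$ have diameter less than $\e$. Contract them
to constant paths on a smaller neighborhood of $\p Q$. This moves their ends
by less than $\e$. The support is now the disjoint union of a compact subset
of $\Int Q\subset Z_1$ and a compact subset of
$K\setminus Q\subset Z_2\cup\dots\cup Z_l$. Apply the induction hypothesis
on $Z\setminus Q$.
\qed

\subsection{Proof of Theorems \ref{thm:confine} and \ref{thm:main}}

{\bf Proof of \ref{thm:confine}.}
Every $u\in\R$ has a neighborhood $\mathcal N$, contained in a chart, with a
fibrewise homotopy $\rho_t:\mathcal N\to\R$ from the inclusion to a map into
$U$. Indeed, join $u$ to a point of $U$ by a path in its fibre, and let
$\mathcal N$ be the product of a small open set in $B$ and a small ball in
$\Phi$. The homotopy $\rho_t$ contracts the ball to its center and then
follows the path.

By \ref{lm:fragment} we may assume that the support consists of disjoint
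compact pieces, each mapped by $G_1$ into such a neighborhood. We treat the
pieces separately. So let $G_1(Z)\subset\mathcal N$.

Apply \ref{lm:main} with $Y=\su G$ and $H_t=\rho_t\circ G_1$. This is
allowed, since $G_1=Df$ outside $Y$. We take $\e$ so small that, over
$\overline O$, the jets $\e$-close to $(\bar f,H_t)$ lie in $\R$ and the jets
$\e$-close to $(\bar f,H_1)$ lie in $U$. Choose $Q'$ and $Q$ as in (2).

Deform $f$ by $f_s$, and move the end point of the rotation by
$H_{\theta_s}$. Outside $\Int Q'$ join $Df_s$ to $H_{\theta_s}$ by the short
geodesic; for $s=0$ this is the original constant path. Extend this homotopy
of paths over $Q'$. We obtain a deformation through formal solutions of
$\R$.

Finally, contract the resulting rotation by a function $\chi$ which equals
$1$ on $Q'$ and is supported in $Q$. Only short geodesics are affected, so
we stay among formal solutions. The new support lies in $Q$. There the new
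end point is $\e$-close to $H_{\theta_1}=H_1$, and hence it lies in $U$.
\qed

\mn
{\bf Proof of \ref{thm:main}.}
If the complete $h$-principle holds, then all jets are flexible. Conversely,
for each flexible jet $u$ let $U_u$ be a neighborhood as in the definition.
Apply \ref{thm:confine} with $U=\bigcup U_u$, and replace $Z$ by
$G_1^{-1}(U)$. By \ref{lm:fragment} we can split the support into disjoint
compact pieces, each mapped by $G_1$ into a single $U_u$. Near each piece we
then have a formal solution of $U_u$, and we deform it to a genuine solution
of $\R$.
\qed

\section{Applications}

\subsection{Relations with constant coefficients}

Let $A\subset\Phi=\mathrm{Sym}^r(\bbR^n)^*\otimes\bbR^q$ be open. It defines
the relation $D^rf\in A$ for maps $f:\bbR^n\to\bbR^q$. Borrowing a term from
homogenization, we call a smooth map $\phi:T^n=\bbR^n/\mathbb Z^n\to\bbR^q$
a {\it corrector} for $\xi\in\Phi$ if $\xi+D^r\phi(x)\in A$ for all $x$.

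\bp\label{thm:periodic}
{\bf (Criterion for the $h$-principle)}
Let $A$ be open, connected and non-empty. The relation $D^rf\in A$ satisfies
the complete $h$-principle if and only if there is a smooth family of
correctors $\phi_\xi$, $\xi\in\Phi$, such that $\phi_\alpha=0$ for at least
one $\alpha$.
\ep

\n
{\bf Proof.}
{\sl Sufficiency.} Clearly $\alpha\in A$. For $\xi$ near $\alpha$ the
corrector $\phi_\xi$ is $C^r$-small. So after multiplying by a cut-off
function of $\xi$ we may assume that $\phi_\xi=0$ on a ball $U\subset A$
around $\alpha$. We show that the jets with top order part $\alpha$ are
flexible.

Let $(f,G)$ be a formal solution with $G_1(Z)\subset U$. For $z=(p,x)$ put
$$
f'(z)=f(z)+N^{-r}\phi_{G_0(z)}(Nx),\qquad
F_t(z)=G_t(z)+(D^r\phi_{G_t(z)})(Nx).
$$
The maps $F_t$ take values in $A$, and $F_1=G_1$. Outside $\su G$ we have
$f'=f$ and $F_t=G_1$. On $\su G$ the values of $F_0$ lie in a compact subset
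of $A$ which does not depend on $N$. Moreover,
$$
D^rf'=F_0+O(1/N),\qquad j^{r-1}f'=j^{r-1}f+O(1/N).
$$
Take $N$ large. Move the end point of the rotation from $F_1$ to $F_0$ along
$F_t$, and then linearly to $D^rf'$. Move $f$ linearly to $f'$. This is the
required deformation, and Theorem \ref{thm:main} applies.

\mn
{\sl Necessity.} Choose $\alpha\in A$ and put $\phi_\xi=0$ for $\xi$ near
$\alpha$. It is enough to show that a family of correctors given near a
closed ball $\Delta$ with center $\alpha$ extends to a neighborhood of any
larger concentric ball $\Delta'$.

Extend $\phi$ from a neighborhood of $\Delta$ to an arbitrary smooth family
on $\Phi$. Using a retraction onto a ball slightly larger than $\Delta$,
extend $F_\xi=\xi+D^r\phi_\xi$ to a map $F:\Phi\times T^n\to A$. Let
$\mu:\Phi\to\Phi$ be a smooth map which is the identity near $\Delta'$ and
equals $\alpha$ outside a compact set. On $\Phi\times T^n$ consider the
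family $\phi_{\mu(\xi)}$ with the linear rotation which ends at
$F_{\mu(\xi)}-\mu(\xi)$. Its support is compact and is disjoint from
$\Delta\times T^n$.

By \ref{lm:fragment}, applied on $(\Phi\setminus\Delta)\times T^n$, we may
assume that each piece of the support lies over a coordinate ball in $T^n$.
Near such a piece add to the family the homogeneous polynomial whose $r$-th
derivative is $\mu(\xi)$. We get a formal solution of the relation
$D^rf\in A$. Deform it to a genuine solution and subtract the polynomial
again. The result is the required extension.
\qed

\subsection{Directed embeddings of closed manifolds}\label{sec:emb}

Solutions of a relation $A\subset\Gr_nW$ in case (E) are called
{\it $A$-directed embeddings}. For an $(n+1)$-dimensional subspace
$E\subset T_wW$ let $\Gr_n(E)$ be the set of all its hyperplanes, oriented
if we work with oriented planes. It is the Gauss image of a round sphere in
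$E$.

\bp\label{thm:sphere}
{\bf (One directed sphere suffices)}
Let $A\subset\Gr_nW$ be open. Suppose that each component of each fibre
$A_w$ contains $\Gr_n(E)$ for some $(n+1)$-dimensional $E\subset T_wW$. Then
smooth $A$-directed embeddings satisfy the complete $h$-principle.
\ep

\n
{\bf Proof.}
By \ref{thm:main} it is enough to show that a plane $L\in\Gr_n(E)$ is a
flexible jet. This is the classical microextension argument. Work in a chart
and write $E=L\oplus\bbR e$. Choose a neighborhood $U$ of $(w,L)$ such that
every $(w',L')\in U$ satisfies
$$
e\notin L',\qquad \Gr_n(L'\oplus\bbR e)\subset A_{w'} . \eqno(3)
$$
Let $(f,G)$ be a formal solution of $U$; we may assume that $G$ is smooth.
Write $G_t=M_tG_0$, where $M_t:Z\to\mathrm{SO}(m)$ is smooth and equals the
identity for $t=0$ and outside $\su G$. The vector field $\nu=M_1^{-1}e$ is
nowhere tangent to $f$. Hence
$$
\hat f(z,\lambda)=f(z)+\lambda\,\nu(z)
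$$
is a family of embeddings near $Z\times0\subset Z\times\bbR$. Rotate its
tangent planes by $M_t$, and contract this rotation away from $Z\times0$ so
that its support becomes compact.

Theorem \ref{thm:local} gives a small isotopy $\hat f_s$ such that, along
$Z\times0$, the plane $\rG d\hat f_s$ is close to
$M_s(G_0\oplus\bbR\nu)$. Put $f_s=\hat f_s|_{Z\times0}$ and
$$
G^s_t=M_{s+t(1-s)}\,M_s^{-1}\,\rG df_s .
$$
The plane $G_1^s$ lies in $M_1M_s^{-1}\rG d\hat f_s$, which is close to
$G_1\oplus\bbR e$. So by (3) it belongs to $A$ when the approximation is good
enough. Thus $(f_s,G^s)$ is a small deformation through formal solutions of
$A$. It starts at $(f,G)$, and $G^1$ is constant.
\qed

\mn
\btl\,
{\bf Example.} Let $G_t$ be any rotation of a closed connected submanifold
$V^n\subset\bbR^m$. Let $E$ be any $(n+1)$-plane which contains one of the
planes $G_1(v)$. Then a $C^0$-small isotopy takes $V$ to a {\it smooth}
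submanifold whose Gauss image lies in a given neighborhood of the connected
set $G_1(V)\cup\Gr_n(E)$, and whose Gauss map is homotopic there to $G_1$.
In this sense one fixed sphere does the work of all the wrinkles.
\btr

\mn
For a general $A$, confinement sharpens Theorem 3.1.1 of \cite{EM09}. Here
the planes are unoriented.

\bp\label{thm:wrinkles}
{\bf (Wrinkles with prescribed tangent planes)}
Let $U\subset A\subset\Gr_nW$ be open sets such that $U$ meets each
component of each fibre of $A$. Let $f$ be an embedding of a closed manifold
which has a rotation ending in $A$. Then $f$ is homotopic through wrinkled
embeddings to an $A$-directed wrinkled embedding whose tangent planes along
all wrinkles lie in $U$.
\ep

\n
{\bf Proof.}
By \ref{thm:confine} we may assume that $G_1$ maps a compact neighborhood
$Q$ of $\su G$ into $U$. Apply \ref{thm:EM} relative to $V\setminus\Int Q$.
\qed

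\subsection{Convex integration along one cube}

A relation $\R\subset J^1(V^n,W^m)$ is called {\it invariant} if each fibre
$\R_{(v,w)}$ is preserved by $\mathrm{GL}^+(T_vV)$. After a choice of bases,
a point of the fibre is a matrix with $n$ columns in $\bbR^m$. A
{\it surrounding cube} is a smooth map $\gamma:[0,1]^n\to\R_{(v,w)}$ of the
form
$$
\gamma(t)=\big(\gamma_1(t_1),\ \gamma_2(t_1,t_2),\ \dots,\
\gamma_n(t_1,\dots,t_n)\big)
$$
which satisfies the following condition for every $i$.
\begin{itemize}
\item[$(*_i)$] For all fixed $t_1,\dots,t_{i-1}$, the vectors
$\gamma_i(t_1,\dots,t_i)$, $t_i\in[0,1]$, together with
$\pm\gamma_1,\dots,\pm\gamma_{i-1}$, generate $\bbR^m$ as a convex cone.
\end{itemize}
These conditions are open. Both they and the relation $\R$ are preserved by
the {\it triangular operations}: multiplying a column by a positive number,
and adding to it a combination of the preceding columns.

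\bp\label{thm:cube}
{\bf (One surrounding cube suffices)}
Let $\R\subset J^1(V,W)$ be open and invariant. If each component of each
fibre of $\R$ contains a surrounding cube, then $\R$ satisfies the complete
$h$-principle.
\ep

\n
{\bf Proof.}
We show that the corner $\gamma(0)$ of a surrounding cube is a flexible jet.
Work in charts adapted to the chosen bases. Write a formal solution as
$(f,F)$, where $F=G_1=(F_1,\dots,F_n)$, and assume that $F$ is smooth. If the
formal solution has values near $\gamma(0)$, then
$$
\Gamma(z;t)=\gamma(t)+F(z)-\gamma(0)
$$
is a family of surrounding cubes in the fibres over $\bar f(z)$, and
$\Gamma(z;0)=F(z)$.

We make the columns holonomic one at a time. Before step $i$ we have a formal
solution $(f,F)$ with compact support $K$, and a family
$\Gamma(z;t_i,\dots,t_n)$ in $\R$ with $\Gamma(z;0)=F(z)$. For $j<i$ the
$j$-th column of $\Gamma$ is $F_j=\p_jf$. For $j\geq i$ it depends only on
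$z,t_i,\dots,t_j$ and satisfies $(*_j)$.

Choose a smooth compactly supported function $\chi:Z\to[0,1]$ which equals
$1$ near $K$. Choose a smooth surjection $\tau:\bbR/\mathbb Z\to[0,1]$
supported in a short interval. If the interval is short enough, then
$$
\eta(z)=\int_0^1\Gamma_i\big(z;\chi(z)\tau(\sigma)\big)\,d\sigma-F_i(z)
$$
is arbitrarily small.

There are smooth functions $\rho(z,\sigma)\geq0$ and $c_j(z)$, vanishing
wherever $\chi\neq1$, such that
$$
\int_0^1\rho(z,\sigma)\,\Gamma_i\big(z;\tau(\sigma)\big)\,d\sigma
+\sum_{j<i}c_jF_j=\p_if-F_i . \eqno(4)
$$
Indeed, by $(*_i)$, at a point $z_0\in K$ the possible values of the left
side form a dense convex subset of $\bbR^m$, and hence all of $\bbR^m$.
Choose $m+1$ data $(\rho,c)$ whose values at $z_0$ span a simplex containing
the right side in its interior. Barycentric coordinates then give a solution
of (4) near $z_0$. Outside $K$ take the zero solution, and combine the local
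solutions by a partition of unity.

By (4), the loop
$$
\Lambda(z,\sigma)=(1+\rho)\,\Gamma_i\big(z;\chi\tau(\sigma)\big)
+\sum_{j<i}c_jF_j-\eta
$$
has mean value $\p_if$. It is constant outside $\su\chi$. Put
$$
f'=f+\frac1N\int_0^{Nx_i}\big(\Lambda(z,\sigma)-\p_if(z)\big)\,d\sigma .
$$
Then $\p_if'=\Lambda(z,Nx_i)+O(1/N)$, while $f$ and its other partial
derivatives change by $O(1/N)$.

Define $\Gamma'(z;t_{i+1},\dots,t_n)$ as follows. Substitute
$t_i=\chi(z)\tau(Nx_i)$ in $\Gamma$, and replace the first $i$ columns by
$\p_1f',\dots,\p_if'$. Apart from the terms $O(1/N)$, this changes a face of
$\Gamma(z;\cdot)$ by subtracting the small vector $\eta/(1+\rho)$ from the
$i$-th column and then applying a triangular operation. So, choosing first
$\tau$ and then $N$, we ensure that $\Gamma'$ lies in $\R$ and satisfies
$(*_j)$ for $j>i$.

The pair $(f',\Gamma'(\cdot\,;0))$ is a formal solution which agrees with
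$(f,F)$ outside $\su\chi$. To join it to $(f,F)$ through formal solutions,
remove the terms $O(1/N)$, then scale $\rho$, $c_j$ and $\eta$ to zero, and
finally scale $\chi$ to zero. This completes step $i$. After $n$ steps the
solution is genuine, and Theorem \ref{thm:main} applies.
\qed

\subsection{Spherical images of hypersurfaces}

Let $V^n$ be closed and oriented, and let $A\subset S^n$ be open. An
immersion $V\to\bbR^{n+1}$ is {\it $A$-directed} if its positive unit normal
takes values in $A$. This is an open invariant relation, and its fibres are
connected if $A$ is.

\bp\label{thm:gauss}
{\bf (Classification of directed hypersurfaces)}
Let $n\geq2$, and let $A\subsetneq S^n$ be either
\begin{itemize}
\item[{\rm (a)}] the complement of a finite set $S$ without antipodal pairs,
or
\item[{\rm (b)}] a connected open set which contains a closed hemisphere.
\end{itemize}
Then $A$-directed immersions satisfy the complete $h$-principle. The space
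of $A$-directed immersions $V\to\bbR^{n+1}$ is weakly equivalent to
$\mathrm{Map}(V,A)\times\mathrm{Fr}^+(V)$, where $\mathrm{Fr}^+(V)$ is the
space of positive trivializations of $TV$.
\ep

\n
{\bf Proof.}
By \ref{thm:cube} we need one surrounding cube. First we construct
independent columns $\gamma_1,\dots,\gamma_{n-1}$ which satisfy
$(*_1),\dots,(*_{n-1})$. Suppose that the first $i-1$ columns are given. The
orthogonal complements of their spans form a trivial bundle of rank at least
$3$ over $[0,1]^{i-1}$. In a trivialization, let $\gamma_i$ be a fixed path
on the unit sphere whose convex hull contains $0$ in its interior.

For $t\in[0,1]^{n-1}$ let $L(t)$ be the span of these $n-1$ columns, and let
$C(t)$ be the unit circle in $L(t)^\perp$. It is enough to find closed arcs
in $C(t)\cap A$ which are longer than $\pi$ and depend smoothly on $t$. Such
an arc, turned in $C(t)$ by a right angle in the appropriate direction, is
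the last column of a surrounding cube.

We are free to apply a generic element of $\mathrm{GL}^+_{n+1}$ to all the
columns. So we may assume that the map
$L:[0,1]^{n-1}\to\Gr_{n-1}(\bbR^{n+1})$ is transversal to finitely many given
submanifolds. The planes orthogonal to one given vector form a submanifold
of codimension $n-1$. Those orthogonal to two independent vectors form one
of codimension $2(n-1)>n-1$.

In case (a), any two points of $S$ are linearly independent. Hence only
finitely many circles $C(t)$ meet $S$, each of them in a single point. Choose
a smooth section of the trivial circle bundle $\{C(t)\}$ which passes through
all these points. Remove from each $C(t)$ a short open arc centered on this
section.

In case (b), no circle $C(t)$ lies in the equator of the hemisphere. Hence
$C(t)$ has a unique point nearest to the pole, and this point depends
smoothly on $t$. Take the arc centered at it whose length is slightly more
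than $\pi$.

Finally, $TS^n$ is trivial over $A\neq S^n$. Therefore a monomorphism
$TV\to\bbR^{n+1}$ with normal in $A$ is the same as a map $V\to A$ together
with a positive trivialization of $TV$.
\qed

\mn
\btl\,
{\bf Remark.} In particular, if $V$ is parallelizable, then every map
$V\to A$ is homotopic in $A$ to the Gauss map of an immersion, and this
immersion can be taken $C^0$-close to any given map $V\to\bbR^{n+1}$. In case
(a) the relation is not ample once $S$ has two points, since the great circle
through them meets $A$ in a set which has a component shorter than $\pi$.
\btr

\section{Appendix: Approximation of rotations}

The following two known theorems were used in Section \ref{sec:emb}. We state
them in the terminology of Section \ref{sec:def}. The first is a special case
of the relative parametric form of \cite[4.4.1]{EM02}; see also Theorem 2.2.1
of \cite{EM09} and the remarks after it. It goes back to Gromov \cite{Gr86}.

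\subsection{Smooth and wrinkled approximations}

\bp\label{thm:local}
{\bf (Smooth approximation along a hypersurface)}
Let $\hat f$ be a family of embeddings into $\bbR^m$, defined on an open
neighborhood of $Z\times0$ in $Z\times\bbR\subset P\times(V\times\bbR)$. Let
$\hat G_t$ be a rotation of $\hat f$ with compact support. Then there is an
arbitrarily $C^0$-small compactly supported isotopy $\hat f_t$, with
$\hat f_0=\hat f$, such that $\rG d\hat f_t$ is arbitrarily close to
$\hat G_t$ along $Z\times0$ for all $t$.
\ep

\n
The second is Theorem 2.5.1 of \cite{EM09}, where wrinkled embeddings and
their Gauss maps are defined.

\bp\label{thm:EM}
{\bf (Wrinkled approximation)}
Any rotation $G_t$ of an embedding $f$ of a closed manifold can be uniformly
approximated by the Gauss maps of a homotopy $f_t$ of wrinkled embeddings
with $f_0=f$. One can require $f_t=f$ on a closed set on which $G_t$ is
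constant.
\ep

\end{document}
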